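\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\Prob}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\one}{\mathbf 1}
\newcommand{\cN}{\mathcal N}
\newcommand{\ee}{\mathbf e}
\DeclareMathOperator{\corank}{corank}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\nul}{nul}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{conj}[theorem]{Conjecture}
\numberwithin{equation}{section}

\title{Rank of Bernoulli matrices at every corank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be an $n\times n$ matrix with i.i.d.\ Bernoulli($p$) entries, where $\frac{\log n}{n}\le p\le\frac12-\varepsilon$. For $1\le k\le n-2$ we prove that
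\[
\Prob\{\corank A\ge k\}=(1+o(1))\,\Prob\{A\text{ has $k$ zero rows or $k$ zero columns}\}
\]
if and only if $\frac{n(n-k)}{k}\min\{1,pk\}^2(1-p)^{n-k}\to0$. For $p=\frac12$ we show that the probability is $(\frac12+o(1))^{kn}$ uniformly in $1\le k\le n$, and we find its exact asymptotics for fixed $k$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A random discrete matrix is expected to lose rank only for the most visible reasons. The model case is the $n\times n$ matrix $B_n$ of independent uniform signs. Koml\'os \cite{Kom} showed that it is singular with probability $o(1)$. Kahn, Koml\'os and Szemer\'edi \cite{KKS} obtained an exponential bound, which was improved in \cite{TV,BVW}, and Tikhomirov \cite{Tik} found the correct rate $(\frac12+o(1))^n$. Recently Hu, Song and Wu \cite{HSW} proved that the probability is $(2+o(1))n^22^{-n}$, which is the probability that two rows or two columns agree up to sign.

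Now let $A$ be an $n\times n$ matrix with i.i.d.\ Bernoulli($p$) entries. When $p$ stays below $\frac12$, singularity is caused by zero rows and columns. This was proved in different ranges of $p$ by Basak and Rudelson \cite{BR}, Litvak and Tikhomirov \cite{LT}, Huang \cite{Hua}, and Jain, Sah and Sawhney \cite{JSS1}. For higher corank, put
\[
\Omega_0(k)=\{A\text{ has at least $k$ zero rows or at least $k$ zero columns}\}.
\]
Part (a) below is the Bernoulli case of a conjecture of Jain, Sah and Sawhney \cite{JSS2}. Part (b) is stated by Hunter, Kwan, Sauermann and Sawhney \cite{HKSS}.

\begin{conj}\label{conj}
(a) Fix $k$ and $p\le\frac12$. Up to a factor $1+o(1)$, the event $\corank A\ge k$ is accounted for by zero rows or columns if $p<\frac12$, and by zero or repeated rows or columns if $p=\frac12$.

(b) $\Prob\{\corank B_n\ge k\}=(\frac12+o(1))^{kn}$ for all $1\le k<n$.
\end{conj}

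For small $p$, part (a) is the case $t=0$ of Huang's tail bound for the singular value $s_{n-k+1}(A)$.

\begin{theorem}[Huang \cite{Hua}]\label{thm:Huang}
For each fixed $k$ there is $c_k\in(0,\frac12)$ such that, for $\frac{\log n}{n}\le p\le c_k$,
\begin{equation}\label{eq:main}
\Prob\{\corank A\ge k\}=(1+o(1))\,\Prob(\Omega_0(k)).
\end{equation}
\end{theorem}

For $k\ge2$ and larger $p$, and for growing $k$, the known estimates are less precise. For fixed $p\le\frac12$, the rate $(1-p+o(1))^{kn}$ was proved in \cite{JSS2} for fixed $k$, and by Song and Wang \cite{SW} for $k=o(\sqrt{\log n})$. A bound $e^{-ckn}$ was proved by Rudelson \cite{Rud} for $k\le c\sqrt n$, and in \cite{HKSS} for sign matrices and all $k$.

Our main result determines exactly when \eqref{eq:main} holds, as long as $p$ stays away from $\frac12$.

\begin{theorem}\label{thm:main}
Fix $\varepsilon>0$. Let $p=p_n$ and $k=k_n$ satisfy
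\[
\frac{\log n}{n}\le p\le\frac12-\varepsilon,\qquad 1\le k\le n-2 .
\]
Then \eqref{eq:main} holds if and only if
\[
\kappa:=\frac{n(n-k)}{k}\,\min\{1,pk\}^2\,(1-p)^{n-k}\longrightarrow0 .
\]
\end{theorem}

The quantity $\kappa$ compares $\Omega_0(k)$ with its nearest competitor, which is a set of $k+1$ columns supported on one row. The following cases are obtained by direct computation.

\begin{corollary}\label{cor}
In the setting of Theorem \ref{thm:main}, formula \eqref{eq:main} holds in each of these cases:
\begin{enumerate}
\item $k=o(n/\log^2n)$;
\item $p(n-k)\ge(1+\varepsilon)\log n$;
\item $p\ge\varepsilon$ and $n-k\to\infty$.
\end{enumerate}
For $p=\frac{\log n}{n}$ it holds only in the first case.
\end{corollary}

The next two theorems include $p=\frac12$.

\begin{theorem}\label{thm:rate}
If $p\le\frac12$ and $pn/\log n\to\infty$, then, uniformly in $1\le k\le n$,
\[
\Prob\{\corank A\ge k\}=(1-p)^{(1+o(1))kn}.
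\]
\end{theorem}

\begin{theorem}\label{thm:half}
If $p=\frac12$ and $k$ is fixed, then
\[
\Prob\{\corank A\ge k\}=\frac{2+o(1)}{k!}\Big(\frac{n^2}{2}\Big)^k2^{-kn}.
\]
This is asymptotically the probability that the rows, or the columns, take at most $n-k$ distinct nonzero values.
\end{theorem}

Normalizing the first row and column of $B_{n+1}$ and eliminating them shows that $\corank B_{n+1}$ has the same law as $\corank A$ with $p=\frac12$. Hence both parts of Conjecture \ref{conj} follow.

Two things are not proved here. We give no singular value estimates, so the case $t>0$ of \cite{Hua} is not superseded. Also, when $p\to\frac12$ we obtain only the exponential rate, except in the case covered by Theorem \ref{thm:half}.

\subsection{Outline of proof}
We split the kernel of $A$ into a part carried by a set of columns of small rank and a part which is spread out. Ranks of such sets are computed modulo $3$. No earlier singularity theorem is used.

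\smallskip\noindent\textbf{Sets of small rank.}
A first moment computation shows that the first part consists of zero columns when $\kappa\to0$. As in \cite{BR,Hua}, columns with few ones are treated separately.

\smallskip\noindent\textbf{Spread kernels.}
As in \cite{KKS}, we ask whether a new row is likely to lie in the row space. If it is not, the dependent rows are expensive. If it is, we reduce about $pk$ kernel vectors to a finite abelian $3$-group. The group is refined greedily until every further refinement reveals a bias. We then count the biased homomorphisms by choosing one at random.

This is a form of Tikhomirov's inversion of randomness \cite{Tik}. The restriction to rows of typical weight comes from \cite{LT,JSS1}, and counting in finite quotients appears in \cite{FJLS,NW}. High Fourier moments averaged over the coefficients were used for a single real vector in \cite{HSW}. Here they are applied to many vectors at once.

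\smallskip\noindent\textbf{Linear corank.}
A matrix of rank $r$ is determined by $r$ of its rows and $r$ of its columns, and the determined entries must again be $0$ or $1$. We exploit this through a bilinear anticoncentration estimate. It was suggested by the theorem of Kupavskii and Weltge \cite{KW} on binary scalar products. Its proof passes to sums by H\"older's inequality, as in \cite{Bou}.

\smallskip\noindent\textbf{Structure of the paper.}
Section \ref{sec:not} lists standard estimates. Part 1 treats the two pieces of the kernel. Part 2 treats large corank and proves the three theorems. The appendix proves the standard estimates and the necessity of $\kappa\to0$.

\section{Notations and standard probability estimates}\label{sec:not}

Throughout, $\frac{\log n}{n}\le p\le\frac12$, $q=1-p$ and $0<\varepsilon\le\frac14$. We take $n$ large in terms of all fixed parameters. We often use $e^{-2p}\le q\le e^{-p}$ and $n\le e^{pn}$. If $p\le\frac12-\varepsilon$, then $q/p\ge1+4\varepsilon$.

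A \emph{Bernoulli} vector or matrix has i.i.d.\ Bernoulli($p$) entries, and $|x|$ is the number of ones in $x$. We write $\ee(t)=e^{2\pi it}$ and $\|t\|=\operatorname{dist}(t,\Z)$. The dual $\widehat G$ of a finite abelian group $G$ consists of its homomorphisms to $\mathbb R/\Z$.

The words rank and corank refer to $\mathbb Q$ unless another field is named. For a set $S$ of columns, or of rows, $\rk S$ is its rank over $\F_3$, and $\nul S=|S|-\rk S$. The rank over $\F_3$ never exceeds the rank over $\mathbb Q$.

Put $E_j=\binom njq^{nj}$. Since $q^n\le1/n$,
\begin{equation}\label{eq:E}
\tfrac14E_k\le E_k(1-q^n)^{n-k}\le\Prob(\Omega_0(k))\le2E_k .
\end{equation}
So \eqref{eq:main} is equivalent to the statement that
\[
P_k:=\Prob\big(\{\corank A\ge k\}\setminus\Omega_0(k)\big)=o(E_k).
\]

The first lemma is a weighted form of Odlyzko's bound \cite{Odl}.

\begin{lemma}\label{lem:odl}
Let $X$ be a Bernoulli vector of length $m$, and let $U$ be an affine subspace of dimension at most $d$ over any field. Then $\Prob\{X\in U\}\le q^{m-d}$. For $1\le z\le q/p$,
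\[
\E\big[z^{|X|}\one_{X\in U}\big]\le q^me^{2zpd},\qquad
\Prob\{X\in U,\ |X|\ge w\}\le q^me^{2zpd}z^{-w}.
\]
\end{lemma}

\begin{lemma}\label{lem:light}
For $0<\gamma<1$ put $\bar\gamma=\gamma\log(1/\gamma)+2\gamma$. If $m\le m_0$, then the sum of $(p/q)^{|x|}$ over all $x\in\{0,1\}^m$ with $|x|\le\gamma pm_0$ is at most $e^{\bar\gamma pm_0}$.
\end{lemma}

\begin{lemma}\label{lem:form}
A linear form over $\F_3$ with $s$ nonzero coefficients, evaluated at a Bernoulli vector, takes any given value with probability at most $1-\frac18\min\{1,ps\}$.
\end{lemma}

Call $(\theta_1,\dots,\theta_h)\in\widehat G^h$ \emph{$L$-free} if $\sum c_a\theta_a=0$ with $c_a\in\Z$ forces every $c_a$ to be divisible by $L$. The next bounds are of Hal\'asz type \cite{Hal}.

\begin{lemma}\label{lem:four}
Let $X$ be a Bernoulli vector and let $L$ be a power of $3$.

(a) Let $w_1,\dots,w_h$ be integer vectors. Suppose that every nontrivial $\F_3$-combination of them has at least $L^2h\log L/(4p)$ nonzero coordinates. Then $(\langle X,w_a\rangle)_{a\le h}$ takes any value modulo $L$ with probability at most $2L^{-h}$.

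(b) If a list $(\theta_b)$ in $\widehat G$ contains $s$ disjoint $L$-free $h$-tuples, then $\sum_bX_b\theta_b$ takes any value with probability at most $(L^{-1}+(ps)^{-1/2})^h$.
\end{lemma}

\part{Treatment for the two parts of the kernel}

\section{Cyclic sets of small rank}

A set $S$ of columns is \emph{cyclic} if each of its columns is an $\F_3$-combination of the others. The empty set is cyclic. Every set contains a cyclic set of the same nullity, namely the union of the supports of its $\F_3$-relations.

Let $\cN(i,j)$ be the expected number of cyclic sets with $\rk S=i$ and $\nul S=j$. Then $\cN(0,j)=E_j$, and $\cN(i,0)=0$ for $i\ge1$. By Lemma \ref{lem:odl},
\begin{equation}\label{eq:crude}
\cN(i,j)\le\binom ni\binom njq^{(n-i)j}.
\end{equation}

\begin{proposition}\label{prop:cyc}
Let $\delta_1>0$ be small in terms of $\varepsilon$. If $p\le\frac12-\varepsilon$, $k\le(1-\varepsilon)n$ and $\kappa\to0$, then, uniformly in $1\le j\le k$,
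\[
\sum_{1\le i\le\delta_1n}\cN(i,j)=o(E_j).
\]
\end{proposition}

\begin{proof}
Put $c=\varepsilon/32$ and assume $\delta_1\le\varepsilon/2$. Let $S$ be cyclic, with $\rk S=i$ and $|S|=s=i+j$.

\smallskip\noindent\underline{Case 1: $i\le c/p$.}
The row space $U\subset\F_3^S$ of the columns in $S$ is spanned by $i$ nonzero rows. Since $S$ is cyclic, $U$ contains no coordinate vector. So every nonzero $0/1$ vector in $U$ has at least two ones, and each spanning row costs a factor $\min\{1,ps\}^2$. The space $U$ is parametrized by $i$ coordinates. Hence each other row lies in $U$ with probability at most
\[
q^s\Big(1+\sum_{a=1}^i\binom ia(p/q)^{\max\{2,a\}}\Big)\le q^se^{8i^2p^2}.
\]
We choose $S$ and the spanning rows. Using $\binom ns\le\binom nj(en/s)^i$, $\binom ni\le(en/i)^i$ and $s(n-i)=jn+i(n-s)$, we get
\[
\cN(i,j)\le E_j\Big(\frac{e^2f(s)}{i}\,e^{8ip^2n}\Big)^i,\qquad
f(s):=\frac{n^2}{s}\min\{1,ps\}^2q^{n-s}.
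\]
The function $f$ is increasing, and $f(k)\le\kappa/\varepsilon$.

If $ip^2n\le1$, we use $f(s)\le f(k+i)\le(1+i)q^{-i}f(k)\le6if(k)$. The bracket is then $O(\kappa)$. If $ip^2n>1$, then $f(s)/i\le(pn)^3e^{-\varepsilon pn/2}$, while $e^{8ip^2n}\le e^{\varepsilon pn/4}$. The bracket is again $o(1)$. So these values of $i$ contribute $o(E_j)$.

\smallskip\noindent\underline{Case 2: $c/p<i\le\delta_1n$.}
Fix $\gamma$ with $\bar\gamma\le\varepsilon/2$. Call a column \emph{light} if it has fewer than $\gamma pn$ ones. Choose a basis $B_0$ of the light columns of $S$ and extend it to a basis $B$ of $S$. Split $S\setminus B$ into its light columns $J_0$ and the rest $J_1$. Put $t=|B_0|$, $j_1=|J_1|$ and $u=t+j_1$. For given $t$ and $j_1$, the number of choices of these sets is at most
\begin{equation}\label{eq:choices}
\binom nj\binom ni2^i\binom n{j_1}.
\end{equation}
Put $c_2=c/128$.

Suppose first that $u\ge c_2/p$. The columns of $B_0$ are light, those of $J_0$ lie in the span of $B_0$, and those of $J_1$ lie in the span of $B$ and are not light. By Lemmas \ref{lem:odl} and \ref{lem:light}, with $z=1+4\varepsilon$, this has probability at most
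\[
(q^ne^{\bar\gamma pn})^t\,q^{(n-t)(j-j_1)}\,(q^ne^{4\delta_1pn}z^{-\gamma pn})^{j_1}\le q^{nj}e^{-c_1pnu}.
\]
Here $c_1=\min\{\varepsilon/2,\frac\gamma2\log z\}$, and we used $n-j\ge\varepsilon n$ and $4\delta_1\le c_1$. Also $\binom n{j_1}\le(epn/c_2)^u\le e^{c_1pnu/2}$. The contribution is therefore at most $E_j\binom ni2^ie^{-c_1c_2n/2}$.

Now suppose that $u<c_2/p$, so that $|B\setminus B_0|\ge i/2$. Since $S$ is cyclic, each column of $B\setminus B_0$ occurs in the expansion of some column of $J_1$. A random combination of these expansions shows that some relation $w\in\F_3^{B\cup J_1}$ has at least $i/4>c/(4p)$ nonzero coefficients in $B\setminus B_0$.

Expose the columns of $B_0$, $J_0$ and $J_1$ first. The probability that $J_0$ lies in the span of $B_0$ is at most $q^{(n-t)(j-j_1)}\le q^{nj}e^{2c_2n}$. By Lemma \ref{lem:form}, a fixed $w$ is then a relation with probability at most $e^{-cn/32}$. There are at most $3^{i+j_1}$ choices of $w$, and
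\[
3^{j_1}\binom n{j_1}\le(3epn/c_2)^{c_2/p}=e^{o(n)}.
\]
By \eqref{eq:choices}, the contribution is at most $E_j\binom ni6^ie^{-cn/64+o(n)}$.

For small $\delta_1$, both bounds are exponentially smaller than $E_j$. Summing over $i$, $t$ and $j_1$ finishes the proof.
\end{proof}

\section{Spread kernels}\label{sec:spread}

In this section $N\subset[n]$ is fixed. The columns of $A$ outside $N$ are fixed $0/1$ vectors, and the columns in $N$ are Bernoulli. All bounds are uniform in these data.

Let $V$ be the row space of $A$ over $\mathbb Q$. Let $K\subset\F_3^n$ be the reduction of the lattice $\ker A\cap\Z^n$. Then $K$ depends only on $V$, and $\dim K=\corank A$. For positive integers $k',D$ and a real $d>0$, consider three properties.
\begin{enumerate}
\item[(S1)] For every $T\subset N$ with $|T|\le Dk'$, the restriction of $K$ to $N\setminus T$ has dimension at least $k'/2$.
\item[(S2)] Some vector of $K$ has at least $dn$ nonzero coordinates in $N$.
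\item[(S3)] For every set $T$ of at most $dn$ rows, the restriction of $\ker A^\top$ to $[n]\setminus T$ has dimension at least $k'$.
\end{enumerate}
Under (S3), there are $k'$ rows outside $T$ that lie in the span of the other $n-k'$ rows. Put
\[
h=\max\{1,\lfloor pk'/20\rfloor\},\qquad\text{so that}\quad pk'\le40h,\quad h/p\le k'+1/p .
\]

\begin{lemma}\label{lem:sub}
Let $L$ be a fixed power of $3$ and let $D\ge L^2\log L$. Under (S1) and (S2), there are $w_1,\dots,w_h\in\ker A\cap\Z^n$ whose restrictions to $N$ satisfy the hypothesis of Lemma \ref{lem:four}(a).
\end{lemma}

\begin{proof}
For $h=1$ use (S2) and $pn\to\infty$. Otherwise put $y=\lceil k'/2\rceil\ge40$. By (S1) we can pick, one after another, $D$ disjoint $y$-sets in $N$ onto each of which $K$ projects surjectively.

Let $w$ be uniform in $K$. On each set it has fewer than $y/3$ nonzero coordinates with probability at most $e^{-2y/9}$, by Hoeffding's inequality. By Markov's inequality, $w$ has at least $Dy/6$ nonzero coordinates in $N$, except with probability $2e^{-2y/9}$.

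Take $h$ independent uniform elements of $K$. Each nontrivial combination of them is uniform. Since $h\le y/20$, we have $3^h\cdot2e^{-2y/9}<1$. So for some choice all these combinations have at least $Dy/6\ge Dh/(4p)$ nonzero coordinates in $N$. Lift this choice to integer kernel vectors.
\end{proof}

When there are linearly many dependent rows, this is already enough.

\begin{proposition}\label{prop:tall}
For every $\delta\in(0,1)$ there is $D$ such that, for every fixed $d>0$ and all $k'\ge1$,
\[
\Prob\{\corank A\ge\delta n,\ \text{\rm(S1), (S2)}\}\le e^{-3pnk'}.
\]
\end{proposition}

\begin{proof}
Choose $L$ with $L^\delta\ge4e^{120}$, and put $D=\lceil L^2\log L\rceil$. Some $\lceil\delta n\rceil$ rows lie in the span $V$ of the others. Expose the others first. By Lemmas \ref{lem:sub} and \ref{lem:four}(a), the probability is at most $2^n(2L^{-h})^{\delta n}\le e^{-120hn}$.
\end{proof}

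The next proposition is the main estimate of the paper.

\begin{proposition}\label{prop:spread}
For every $\eta\in(0,1)$ there are $\tau>0$ and $D$ with the following property. For every $d>0$ there is $\delta>0$ such that, if $|N|\ge(1-\tau)n$ and $1\le k'\le\delta n$, then
\[
\Prob\{\text{\rm(S1), (S2), (S3)}\}\le\Lambda^{k'},\qquad
\Lambda:=n^2q^nz^{-pn/2}e^{\eta pn},
\]
where $z=\min\{q/p,e^6\}$.
\end{proposition}

\begin{proof}
Call a row \emph{regular} if it has at least $pn/2$ ones in $N$. Put
\[
\beta=q^nz^{-pn/2}e^{\eta pn/4}\ge e^{-5pn},\qquad \rho=n\beta e^{\eta pn/4},\qquad\zeta=\frac1{pn}.
\]
By Lemma \ref{lem:odl}, we can fix $\tau\le\frac1{10}$, depending on $\eta$, so that a Bernoulli vector $X$ on $N$ satisfies
\begin{equation}\label{eq:beta}
\Prob\{X\in U,\ |X|\ge pn/2\}\le\beta\quad\text{for all }U\subset\F_3^N\text{ with }\dim U\le\tau n .
\end{equation}
A power $L$ of $3$ will be chosen in Step 3 in terms of $\eta$ only. We put $D=\lceil L^2\log L\rceil$, and we choose $\delta$ last.

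\smallskip\noindent\underline{Step 1: Reduction.}
Put $t=\lceil4000h/p\rceil$. For small $\delta$ we have $t\le\min\{d,\frac12\}n$. By Chernoff's bound, a row is irregular with probability at most $e^{-pn/12}$. So there are at least $t$ irregular rows with probability at most
\[
(en/t)^te^{-pnt/12}\le e^{-240hn}.
\]
Assume from now on that there are fewer.

Let $R_i$ denote a fresh copy of row $i$, with the same fixed entries outside $N$. Put $\pi_i(V)=\Prob\{R_i\in V,\ R_i\text{ regular}\}$. By (S3), some $k'$ regular rows lie in the span $V$ of the other rows. Exposing the other rows first, we see that the case $\max_i\pi_i(V)<\rho$ has probability at most $(n\rho)^{k'}$.

We shall show that the case $\max_i\pi_i(V)\ge\rho$ has probability at most $e^{-240hn}$. This suffices, because $e^{-240hn}\le e^{-6pnk'}$ and $n\rho\ge e^{-5pn}$.

\smallskip\noindent\underline{Step 2: Choice of a finite quotient.}
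For a homomorphism $\psi$ from $\Z^n$ to a finite abelian group $G$, define
\begin{align*}
W(\psi)&=\frac{|G|}n\sum_{i}\Prob\{\psi(R_i)=0,\ R_i\text{ regular}\},\\
F_\psi(\theta)&=\frac1n\sum_i\E\big[\one_{R_i\text{ regular}}\,\ee(\theta(\psi(R_i)))\big]\qquad(\theta\in\widehat G).
\end{align*}
These depend only on $\psi$ and the fixed columns.

Take $w_1,\dots,w_h$ from Lemma \ref{lem:sub}, and let $\varphi(x)=(\langle x,w_a\rangle)_{a\le h}\in\Z^h$. For a subgroup $H\subset\Z^h$ of finite index, write $W(H)=W(\varphi\bmod H)$. Lemma \ref{lem:four}(a) gives $W(L\Z^h)\le2$. Since $\varphi$ vanishes on $V\cap\Z^n$,
\begin{equation}\label{eq:Wlow}
W(H)\ge[\Z^h:H]\,\rho/n .
\end{equation}

Start from $H=L\Z^h$. As long as possible, pass to a subgroup of index $3$ for which $W$ increases by at most $\zeta$. After $s$ steps, \eqref{eq:Wlow} gives $3^se^{-5pn}\le2+s\zeta$. So the process stops within $10pn$ steps. At the end $W(H)\le12$, and $W(H')>W(H)+\zeta$ for \emph{every} subgroup $H'\subset H$ of index $3$.

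Let $G=\Z^h/3H$ and $\psi=\varphi\bmod3H$. Then $\psi$ kills every row of $A$. By \eqref{eq:Wlow}, for small $\delta$,
\begin{equation}\label{eq:G}
W(\psi)\le12\cdot3^h,\qquad |G|\le12\cdot3^hn/\rho\le e^{-\eta pn/8}/\beta\le e^{5pn}.
\end{equation}

Identify $G$ with $\bigoplus_{a\le h}\Z/3^{e_a}$, where every $3^{e_a}>L$. Let $\chi_1,\dots,\chi_h$ be the standard generators of $\widehat G$, and put $\Theta_a=\{\chi_a,-\chi_a\}+3\widehat G$. The annihilator of $H/3H$ is $3\widehat G$. The subgroup $3\widehat G\cup\Theta_a$ is the annihilator of $H'/3H$ for some $H'\subset H$ of index $3$. Fourier inversion therefore gives
\begin{equation}\label{eq:bias}
\Delta_a(\psi):=\sum_{\theta\in\Theta_a}F_\psi(\theta)=W(H')-W(H)>\zeta\qquad(a\le h).
\end{equation}
Every tuple in $\Theta_1\times\dots\times\Theta_h$ generates $\widehat G$. It is thus a basis of $\widehat G/L\widehat G\cong(\Z/L)^h$, and so it is $L$-free.

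\smallskip\noindent\underline{Step 3: Biased homomorphisms are rare.}
Put $M=21000$. Fix a group $G$ as above that satisfies \eqref{eq:G}, and let $\psi:\Z^n\to G$ be a uniformly random homomorphism. We claim that
\begin{equation}\label{eq:rare}
\Prob_\psi\{\Delta_a(\psi)>\zeta\text{ for all }a\le h\}\le e^{-Mhn}.
\end{equation}
Put $s=2\lceil L^2/p\rceil$ and $m=sh$. For small $\delta$ we have $m\le4L^2h/p\le\tau n$. Let $\Theta=\prod_a\Theta_a^s\subset\widehat G^m$.

Each $\Delta_a$ is real, since $\Theta_a=-\Theta_a$. Expand $\prod_a\Delta_a^s$ as a sum over $\theta\in\Theta$, using $m$ independent rows $R^{(1)},\dots,R^{(m)}$. Averaging a term over $\psi$ gives the indicator that $\sum_bR^{(b)}_c\theta_b=0$ for all $c\in[n]$. Dropping the conditions with $c\notin N$, we obtain
\[
\E_\psi\prod_a\Delta_a^s\le\E\big[Z\,\one_{\text{all rows of $X$ are regular}}\big],\qquad Z=\#\{\theta\in\Theta:\theta^\top X=0\},
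\]
where $X$ is an $m\times|N|$ Bernoulli matrix.

Let $m-b$ be the rank of $X$ over $\F_3$. Any $m-b$ columns that are independent modulo $3$ define a surjection $\widehat G^m\to\widehat G^{m-b}$. They leave exactly $|G|^b$ solutions $\theta\in\widehat G^m$. Put $C_1=8(M+1)/\eta$ and $b_0=\lceil C_1h/p\rceil$.

By \eqref{eq:beta} and \eqref{eq:G}, the values $b\ge b_0$ contribute at most
\[
\sum_{b\ge b_0}\binom mb(|G|\beta)^b\le2^me^{-(M+1)hn}.
\]
For $b<b_0$, choose the $m-b$ independent columns and expose them. At most $|G|^{b_0}\le e^{10C_1hn}$ candidates $\theta\in\Theta$ remain. By Lemma \ref{lem:four}(b), each further column annihilates a given candidate with probability at most $(2/L)^h$. There are at least $n/2$ further columns. So these values of $b$ contribute at most
\[
2^ne^{10C_1hn}(2/L)^{hn/2}\le e^{-(M+1)hn},
\]
once $L$ is large in terms of $\eta$.

Since $m\log(3pn)=o(hn)$, we have $\zeta^{-m}(2^m+1)\le e^{hn}$. As $s$ is even, Markov's inequality gives \eqref{eq:rare}.

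\smallskip\noindent\underline{Step 4: Union bound.}
There are at most $2^{5pn}$ choices of $(e_a)$. For each of them, at most $|G|^ne^{-Mhn}$ homomorphisms satisfy \eqref{eq:bias}. Fix one with $W(\psi)\le12\cdot3^h$, and fix $n-t$ rows. By the AM--GM inequality, these rows are all regular and killed by $\psi$ with probability at most $(24\cdot3^h/|G|)^{n-t}$. Since $|G|^t\le e^{20005hn}$, the total probability is at most
\[
2^{5pn}\,2^n\,(24\cdot3^h)^n\,e^{20005hn}\,e^{-Mhn}\le e^{-240hn}.\qedhere
\]
\end{proof}

\part{Large corank and proof of the main theorems}

\section{Typical realization of $A$ for corank of order $n$}

From now on all entries of $A$ are random again. In this section $\ell$ is a prime in $[\log^2n,2\log^2n]$. For $F\subset\{0,1\}^r$, we write $\Prob(F)$ for its Bernoulli measure.

\subsection{A bilinear estimate}

\begin{lemma}\label{lem:bil}
Fix $\eta\in(0,1)$. Let $r\le n$, and let $B$ be an invertible $r\times r$ matrix over $\F_\ell$. Suppose that $F,F'\subset\{0,1\}^r$ satisfy $\Prob(F)\Prob(F')\ge q^re^{\eta n}$. Let $X,Y$ be independent Bernoulli vectors conditioned to lie in $F$ and $F'$, respectively. Then
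\[
\Prob\{X^\top BY\in\{0,1\}\}<4/\ell .
\]
\end{lemma}

\begin{proof}
Fix $0<\xi<\eta/8$ with $\sum_{i\le2\xi n}\binom ni\le e^{\eta n/8}$. Let $\mu$ be the law of $X$. Call a coordinate $i$ \emph{active} for $x\in F$ if, given that $X$ starts with $x_1,\dots,x_{i-1}$, both values of $X_i$ have probability at least $\xi$. Define $a$ by $q^{r-a}=\Prob(F)e^{-\eta n/4}$. Let $\mu'$ be the restriction of $\mu$ to vectors with at least $a$ active coordinates.

We first show that $\mu'$ has almost full mass. Call an inactive coordinate \emph{surprising} if $x$ takes the less likely value there. Under $\mu$, there are more than $2\xi n$ such coordinates with probability at most $e^{-\xi n/3}$. Given the set of surprising coordinates, each inactive coordinate is determined by the earlier ones. Hence the vectors with that set and fewer than $a$ active coordinates have Bernoulli measure at most $q^{r-a}$. So $\mu-\mu'$ has mass at most $e^{-\xi n/3}+e^{-\eta n/8}$.

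Put $m=\ell^3$. Let $\mu^*$ be the image of $(\mu')^{\otimes2m}$ in $\F_\ell^r$ under the signed sum
\[
x^{(1)}+\dots+x^{(m)}-x^{(m+1)}-\dots-x^{(2m)}.
\]
Draw $2m$ independent samples from $\mu$, one coordinate at a time. Suppose that coordinate $i$ is active for at least $2\xi m$ samples. By \eqref{eq:char}, the $i$th coordinate of the signed sum then takes any value with conditional probability at most $1/\ell+e^{-8\xi^2\ell}\le2/\ell$. If every sample has at least $a$ active coordinates, this happens for at least $a-\xi r$ indices $i$. Therefore
\[
\|\mu^*\|_2^2\le\|\mu^*\|_\infty\le(2/\ell)^{a-\xi r}.
\]

Define $b,\nu',\nu^*$ from $Y$ in the same way. The hypothesis gives $q^{r-a-b}\ge e^{\eta n/2}$, and so $a+b-2\xi r\ge r+\eta n/4$. For nonzero $t\in\F_\ell$, apply H\"older's inequality twice, and then Cauchy--Schwarz and Parseval:
\begin{align*}
\Big|\iint\ee(tx^\top By/\ell)\,d\mu'\,d\nu'\Big|^{4m^2}
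&\le\iint\ee(tx^\top By/\ell)\,d\mu^*d\nu^*\\
&\le\ell^{r/2}\|\mu^*\|_2\|\nu^*\|_2\le e^{-n}.
\end{align*}
By Fourier inversion, $X^\top BY$ takes each value with probability at most $1/\ell+e^{-n/(4\ell^6)}+e^{-\Omega(n)}<2/\ell$.
\end{proof}

\begin{lemma}\label{lem:block}
Let $B$ be as above and let $k\le n$. Let $X$ and $Y$ be independent Bernoulli matrices of sizes $k\times r$ and $r\times k$. Then, uniformly,
\[
\Prob\{XBY\in\{0,1\}^{k\times k}\}\le q^{rk}e^{o(n^2)}.
\]
\end{lemma}

\begin{proof}
Let $X_1,\dots,X_k$ be the rows of $X$. Let $F_i$ be the set of $y\in\{0,1\}^r$ with $X_aBy\in\{0,1\}$ for all $a\le i$. The probability in question is $\E\,\Prob(F_k)^k$.

Call $i$ \emph{stable} if $\Prob(F_i)\ge(4/\ell)\Prob(F_{i-1})$. Since $0\in F_k$, we have $\Prob(F_k)\ge e^{-n}$. So all but $o(n)$ indices are stable.

Fix $\eta$ and put $\alpha=\min\{1,q^re^{\eta n}\}$. Condition on $X_1,\dots,X_{i-1}$, and apply Lemma \ref{lem:bil} to $F_{i-1}$ and the set of values of $X_i$ that make $i$ stable. This gives
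\[
\Prob(F_{i-1})\,\Prob\{i\text{ is stable}\mid X_1,\dots,X_{i-1}\}\le\alpha .
\]
Summing over the possible sets $I$ of stable indices,
\[
\E\,\Prob(F_k)^k\le\sum_I\E\prod_{i\in I}\Prob(F_{i-1})\one_{i\text{ stable}}\le2^k\alpha^{k-o(n)}\le q^{rk}e^{\eta n^2+o(n^2)}.
\]
Since $\eta$ is arbitrary, the lemma follows.
\end{proof}

\subsection{Stability}
Suppose $\corank A=k$. A set of $k$ rows is \emph{removable} if the other rows form a basis of the row space, and similarly for columns. Let $I$ and $J$ be removable sets of rows and of columns. Over any field, $M=A_{I^c,J^c}$ is then invertible, and
\begin{equation}\label{eq:schur}
A_{I,J}=A_{I,J^c}M^{-1}A_{I^c,J}.
\end{equation}
Let $\mathcal E(k,w)$ be the event that $\corank A=k$ and $|A_{I,J}|\ge w$ for some removable pair $I,J$.

\begin{lemma}\label{lem:rem}
We have $\Prob(\mathcal E(k,w))\le4^n(p/q)^w$. If $p$ is bounded below by a positive constant, then also $\Prob(\mathcal E(k,w))\le q^{kn}(p/q)^we^{o(n^2)}$.
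\end{lemma}

\begin{proof}
The first bound follows from \eqref{eq:schur}, because $A_{I,J}$ is determined by the other entries.

For the second, let $c_\ell$ be the corank of $M$ modulo $\ell$. Then $\prod_\ell\ell^{c_\ell}\le|\det M|\le n^n$. The product of the primes in $[\log^2n,2\log^2n]$ is at least $e^{(\log^2n)/2}$. So $c_\ell\le2n/\log n$ for some such $\ell$.

Let $k_1\ge k$ be the corank of $A$ modulo this prime. Take a largest submatrix of $M$ that is invertible modulo $\ell$, and extend it to such a submatrix $M_1$ of $A$ of size $n-k_1$. This adds $o(n)$ rows and columns. So the $k_1\times k_1$ block complementary to $M_1$ has at least $w-o(n^2)$ ones.

Fix $\ell$, $k_1$, and the position and entries of $M_1$. By Lemma \ref{lem:block}, the right side of \eqref{eq:schur} for $M_1$ is a $0/1$ matrix modulo $\ell$ with probability at most $q^{(n-k_1)k_1}e^{o(n^2)}$. If that matrix has at least $w-o(n^2)$ ones, the complementary block equals it with probability at most $q^{k_1^2}(p/q)^{w-o(n^2)}$. There are $e^{O(n)}$ choices of $\ell$, $k_1$ and the position.
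\end{proof}

\begin{proposition}\label{prop:stab}
Fix $\eta\in(0,\frac12)$ and let $p\le\frac12-\varepsilon$. There is $c>0$ such that the following holds for all $k$. Outside an event of probability $q^{kn}e^{-cpn^2}$, if $\corank A\ge k$, then some set $S$ of rows or of columns has $\rk S\le\eta n$ and $\nul S\ge k-\eta n$.
\end{proposition}

\begin{proof}
It suffices to find such a set with rank and nullity taken over $\mathbb Q$. We may also assume $\corank A=k$, and sum over the exact corank afterwards. If $k\le\eta n$, the empty set works. So let $k>\eta n$, and suppose that there is no such set.

Put $T=\lceil2/\eta^2\rceil$ and $k_0=k-n/T$. Choose $T$ removable sets of rows in turn, each covering as many new rows as possible, and let $I$ be their union. The numbers of new rows are nonincreasing. So every removable set has at most $n/T$ rows outside $I$. Extending a basis of $I$ to a basis of all rows, we see that $I$ has nullity at least $k_0$. By assumption its rank exceeds $\eta n$, so $a:=|I|\ge k_0+\eta n$. In the same way we get a set $J$ of columns with $b:=|J|\ge k_0+\eta n$. Fix $\gamma$ with $\bar\gamma\le\eta^2/4$.

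\smallskip\noindent\underline{Case 1: $|A_{I,J}|\ge\gamma pn^2$.}
Then $\mathcal E(k,\gamma pn^2/T^2)$ holds. If $p$ is below a small constant $p_0$, the first bound of Lemma \ref{lem:rem} is at most $4^ne^{-3pn^2}$. If $p\ge p_0$, use the second bound and $q/p\ge1+4\varepsilon$. In both cases we get $q^{kn}e^{-cpn^2}$.

\smallskip\noindent\underline{Case 2: $|A_{I,J}|<\gamma pn^2$.}
For fixed $I,J$ this has probability at most $q^{ab}e^{\bar\gamma pn^2}$, by Lemma \ref{lem:light}. The independent block $A_{I,J^c}$ has rank at most $a-k_0$. By Lemma \ref{lem:odl}, this has probability at most $2^nq^{k_0(n-b-a+k_0)}$. Now
\[
ab+k_0(n-b-a+k_0)=k_0n+(a-k_0)(b-k_0)\ge kn+\eta^2n^2/2 .
\]
Summing over $I$ and $J$ gives at most $8^nq^{kn}e^{-\eta^2pn^2/4}$, which suffices as $pn\to\infty$.
\end{proof}

\section{Typical realization of $A$ for small rank}

\begin{proposition}\label{prop:low}
There is $\delta_0>0$, depending on $\varepsilon$, with the following property. If $p\le\frac12-\varepsilon$, $2\le r=n-k\le\delta_0n$ and $rq^r\to0$, then $P_k=o(E_k)$.
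\end{proposition}

\begin{proof}
Fix $\gamma$ with $\bar\gamma\le\frac18$. Put $z=1+4\varepsilon$, $c=\gamma\log z$, $\delta'=c/100$ and $\delta_0=c\delta'/100$. From $rq^r\le1$ we get $pn\ge\frac{n\log r}{2r}\ge\frac{\log n}{4\delta_0}$. Thus $n\le e^{4\delta_0pn}$.

Suppose $\rank A\le r$. Let $X$ and $Y$ be the sets of rows and of columns with at least $\gamma pn$ ones, and put $x=|X|$, $y=|Y|$. Choose $r$ spanning rows and apply Lemma \ref{lem:odl} to the others. This shows that the case $x\ge\delta'n$ has probability at most
\[
4^nq^{(n-r)^2}(e^{4pr}e^{-cpn})^{\delta'n-r}=o(q^{kn}).
\]
The same holds for $y$. So assume $x,y\le\delta'n$.

Let $B=A_{X^c,Y^c}$ have rank $s$. Write $\rank A_{[n],Y^c}=s+a$ and $\rank A_{X^c,[n]}=s+b$. The Frobenius rank inequality gives $g:=r-a-b\ge s$. Choose a set $X_0\subset X$ of $a$ rows which, together with the rows of $B$, span the row space of $A_{[n],Y^c}$. Choose $Y_0\subset Y$ of size $b$ in the same way. Put $d=(x-a)+(y-b)$, and fix $X,Y,X_0,Y_0,s$.

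The block $B$ is determined by $s$ of its rows and $s$ of its columns, each with fewer than $\gamma pn$ ones. By Lemma \ref{lem:light}, it costs at most
\[
n^{2s}q^{(n-x)(n-y)}e^{2\bar\gamma pns}\le q^{(n-x)(n-y)}e^{pns/2}.
\]

For each of the $d$ lines $v$ in $X\setminus X_0$ or $Y\setminus Y_0$, insert the factor $z^{|v|}e^{-cpn}\ge1$. Expose $B$ and the lines in $X_0$ and $Y_0$ outside $X\times Y$. On $Y^c$, each row of $X\setminus X_0$ lies in a known space of dimension at most $r$. By Lemma \ref{lem:odl} it contributes at most $q^{n-y}e^{4pr}$, and likewise for columns. At most $d\delta'n$ entries of $X\times Y$ carry a factor $z$ or $z^2$, and each of them contributes at most $e^{3p}$. The total exponent of $q$ is
\[
n^2-n(a+b)+ab-(x-a)(y-b),
\]
and $q^{-(x-a)(y-b)}\le e^{2\delta'pnd}$. The $d$ lines can be chosen in at most $n^d$ ways. So, for given $a,b,s,x,y$, the probability is at most
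\[
\binom na\binom nbq^{n^2-n(a+b)+ab}\,e^{pns/2}\,e^{-cpnd/2}.
\]

We have $\binom na\binom nb\le\binom nr\binom rae^{2ab/n}$ and $q^{ab}\le q^{a(r-a)}e^{png/4}$. Dividing by $E_k=\binom nrq^{n^2-nr}$ therefore leaves at most
\begin{equation}\label{eq:sigma}
\sigma_a\,e^{-png/4}e^{-cpnd/2},\qquad\sigma_a:=\binom raq^{a(r-a)}e^{\min\{a,r-a\}}.
\end{equation}
Here $\sigma_a=\sigma_{r-a}$ and $\sigma_0=1$. For $1\le a\le r/2$, log-convexity of $q^{-a}/a$ gives
\[
\sigma_a\le(e^2rq^{r-a}/a)^a\le\big(2e^2\max\{rq^r,q^{r/2}\}\big)^a .
\]
So $\sum_{0<a<r}\sigma_a=o(1)$. Hence the terms \eqref{eq:sigma} sum to $o(1)$, apart from those with $g=d=0$ and $a\in\{0,r\}$. In those two cases $B=0$, one of $X,Y$ is empty, and the other has size $r$. Then $\Omega_0(k)$ holds.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:rate}}\label{sec:proof}

We begin with a deterministic decomposition of the kernel.

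\begin{lemma}\label{lem:dec}
Let $\corank A\ge k$, and put $d=\delta_1/4$. Suppose that a set $S_0$ of columns has $\rk S_0\le\delta_1n/4$ and $\nul S_0\ge k-\delta_1n/(8D)$. Then there is a cyclic set $S$ with $\rk S\le\delta_1n$ whose nullity $j$ satisfies one of the following:
\begin{enumerate}
\item $j=k$;
\item $\nul S_0\le j<k$, and (S1), (S2) hold with $N=[n]\setminus S$ and $k'=k-j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that some set of rank at most $\delta_1n$ has nullity at least $k$. Delete columns until the nullity is $k$, and take the cyclic part. This gives (1). So assume that there is no such set.

Choose $S_1\supset S_0$ to maximize $2D\min\{k,\nul S_1\}-|S_1|$. Comparison with $S_0$ gives $|S_1\setminus S_0|\le\delta_1n/4$. So $\rk S_1\le\delta_1n/2$ and $j:=\nul S_1<k$. Let $S$ be the cyclic part of $S_1$.

If $|T|\le Dk'$, maximality gives $\nul(S_1\cup T)\le j+k'/2$. The vectors of $K$ that vanish on $N\setminus T$ are relations supported on $S_1\cup T$. Since $\dim K\ge k$, this proves (S1).

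Now let $T\subset N$ be the set of coordinates in $N$ where $K$ is not identically zero. Then $\nul(S\cup T)\ge k$, so $|T|>\delta_1n/2$. A random element of $K$ has on average $2|T|/3$ nonzero coordinates in $N$. This proves (S2).
\end{proof}

\subsection{Corank at most $\delta n$}\label{sub:small}
Given $\eta$, take $\tau$ and $D$ from Proposition \ref{prop:spread}. Choose any $\delta_1\le\tau/2$ and put $d=\delta_1/4$. Then take $\delta\le\min\{\tau/2,\delta_1/(8D)\}$ from the same proposition. Let $k\le\delta n$ and $\corank A\ge k$.

Among all sets of rows and all sets of columns with $\rk\le\delta_1n/4$, let $S_0$ have the largest nullity. After transposing if necessary, it is a set of columns. Apply Lemma \ref{lem:dec}. In case (2), every set of at most $dn$ rows has nullity at most $j$, over $\F_3$ and hence over $\mathbb Q$. This gives (S3). We have shown:
\begin{enumerate}
\item[($*$)] $A$ or $A^\top$ has a cyclic set $S$ of columns, with $\rk S\le\delta_1n$ and $\nul S=j\le k$, such that either $j=k$, or (S1)--(S3) hold with $N=[n]\setminus S$ and $k'=k-j$.
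\end{enumerate}
Note that $|S|\le\tau n$. If $j=k$ and $\rk S=0$, then $\Omega_0(k)$ holds. Sum over $S$, condition on its columns, and apply Proposition \ref{prop:spread}. We obtain
\begin{equation}\label{eq:master}
P_k\le2\sum_{1\le i\le\delta_1n}\cN(i,k)+2\sum_{0\le j<k}\ \sum_{0\le i\le\delta_1n}\cN(i,j)\,\Lambda^{k-j}.
\end{equation}

\subsection{Proof of Theorem \ref{thm:main}}
The necessity of $\kappa\to0$ is Proposition \ref{prop:nec}. Assume now that $\kappa\to0$. By passing to subsequences, we may treat three ranges separately.

If $r=n-k\le\delta_0n$, then $\kappa\ge rq^r$, and Proposition \ref{prop:low} applies. Otherwise, decreasing $\varepsilon$, we may assume $k\le(1-\varepsilon)n$. Then
\begin{equation}\label{eq:ratio}
E_j\le E_k(\varepsilon q^n)^{-(k-j)}\qquad(0\le j\le k).
\end{equation}

Take $\eta=\varepsilon/4$. We claim that $\Lambda\le q^ne^{-\varepsilon pn/2}$. If $z=e^6$, this follows from $n^2\le e^{2pn}$. Otherwise $p$ is bounded below, so $n^2=e^{o(pn)}$, while $\log z\ge2\varepsilon$. Take $\delta_1$ small enough for Proposition \ref{prop:cyc}, and let $\delta$ be as in Section \ref{sub:small}. For $k\le\delta n$, Proposition \ref{prop:cyc}, \eqref{eq:master} and \eqref{eq:ratio} give
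\[
P_k\le o(E_k)+4E_k\sum_{k'\ge1}\big(\varepsilon^{-1}e^{-\varepsilon pn/2}\big)^{k'}=o(E_k).
\]

Finally let $\delta n<k\le(1-\varepsilon)n$. Now take $D$ from Proposition \ref{prop:tall} for this $\delta$, and apply Proposition \ref{prop:stab} with $\eta=\delta_1/(8D)$. Outside an event of probability $o(E_k)$, Lemma \ref{lem:dec} applies to $A$ or $A^\top$. By Proposition \ref{prop:tall}, inequality \eqref{eq:master} holds with $\Lambda$ replaced by $e^{-3pn}\le q^ne^{-pn}$, up to an additive $o(E_k)$. The same summation gives $P_k=o(E_k)$. \qed

\subsection{Proof of Theorem \ref{thm:rate}}
The lower bound $q^{kn}$ is immediate.

Let $p\le\frac14$, and fix $\eta>0$. For $k\le(1-\eta)n$, Corollary \ref{cor}(2) and \eqref{eq:E} bound the probability by $3E_k=q^{(1+o(1))kn}$. For larger $k$, monotonicity in $k$ gives the bound $q^{(1-\eta-o(1))kn}$.

Let $\frac14\le p\le\frac12$, and fix $\eta>0$. Then $\Lambda\le q^ne^{\eta n}$. By \eqref{eq:crude}, we can choose $\delta_1$ so small that $\sum_{i\le\delta_1n}\cN(i,j)\le(q^ne^{\eta n})^j$ for all $j$. For $k\le\delta n$, \eqref{eq:E} and \eqref{eq:master} give the bound $q^{kn}e^{2\eta kn}$. For $k>\delta n$, sum Lemma \ref{lem:rem} with $w=0$ over all coranks at least $k$. This gives $q^{kn}e^{o(n^2)}=q^{(1+o(1))kn}$.

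In both cases $\eta$ is arbitrary. \qed

\section{Proof of Theorem \ref{thm:half}}

In this section $p=\frac12$ and $k$ is fixed. We need to replace the loss $e^{\eta pn}$ in Proposition \ref{prop:spread} by a polynomial. Following \cite{HSW}, we classify frequencies by the codimension and the density of their sets of relations. Working modulo $3$ gives a short proof of the count.

\begin{lemma}\label{lem:freq}
There is an absolute constant $c>0$ with the following property. For every $M\ge1$ there is a power $L$ of $3$ such that, whenever $G$ is a cyclic $3$-group with $|G|\le9\cdot2^nn^{-3/2}$ and $m=2\lfloor cn\rfloor$,
\[
\sum_{\theta\in\widehat G^m:\ L\theta_a\ne0\ \forall a}\Big(\frac{|R(\theta)|}{2^m}\Big)^{n-2k}\le e^{-Mn}.
\]
Here $R(\theta)=\{x\in\{0,1\}^m:\sum_ax_a\theta_a=0\}$.
\end{lemma}

\begin{proof}
Let $U$ be the $\F_3$-span of $R=R(\theta)$, and write $\dim U=r=m-b$. Define the integer $u\ge0$ by $2^{r-u-1}<|R|\le2^{r-u}$. For some set $I$ of $r$ coordinates, $U$ is the graph of $b$ linear forms $f_1,\dots,f_b$ on $\F_3^I$. Let $y$ be uniform in $\{0,1\}^I$. Then $(y,f(y))\in R$ with probability greater than $2^{-u-1}$.

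\smallskip\noindent\underline{Step 1: Structure of $U$.}
We select forms $g_1,\dots,g_l$ among the $f_a$, and disjoint $l$-sets $B_1,B_2\subset I$, so that $g=(g_1,\dots,g_l)$ is invertible on each of $B_1$ and $B_2$. Start with $l=0$.

Suppose that some $f_a$, after subtracting any combination of the $g$'s, still has at least two nonzero coefficients outside $B_1\cup B_2$. For $i=1,2$, subtract the combination that agrees with $f_a$ on $B_i$, and add to $B_i$ a new coordinate where the difference is nonzero. The two new coordinates can be chosen distinct. Put $g_{l+1}=f_a$ and continue.

At the end, each $f_a$ is a combination of the $g$'s plus a form supported on $B_1\cup B_2$ and at most one \emph{extra} coordinate.

Let $y'$ be uniform in $\{0,1\}^l$ and independent of $y$. The system $g(y)-y'=0$ contains three disjoint invertible blocks. A uniform bit has Fourier coefficients of moduli $1,\frac12,\frac12$ modulo $3$, and their cubes have mean $\frac5{12}$. By Fourier inversion and H\"older's inequality,
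\[
2^{-u-1}<\Prob\{g(y)\in\{0,1\}^l\}=2^l\,\Prob\{g(y)=y'\}\le(5/6)^l .
\]
So $l\le4(u+1)$. For given $l$, there are at most $4^m3^{ml}$ choices of $I$, $B_1\cup B_2$ and $g$. There are then at most $3^{3l}(2m+1)$ choices for each $f_a$. Hence there are at most $m^be^{O((u+1)m)}$ choices of $U$.

\smallskip\noindent\underline{Step 2: Counting $\theta$.}
Fix $U$ and $u$. There are at most $2^{r^2}$ ordered bases of $U$ in $\{0,1\}^m$, and each of them annihilates exactly $|G|^b$ tuples $\theta$. On the other hand, $R(\theta)$ contains at least
\[
\prod_{a=0}^{r-1}\max\{1,|R|-2^a\}\ge2^{r^2-(2u+3)r}
\]
ordered bases. So at most $|G|^b2^{(2u+3)m}$ tuples have the given $U$ and $u$. With Step 1, the number of tuples with parameters $(b,u)$ is at most $(m|G|)^be^{C(u+1)m}$, for an absolute constant $C\ge1$.

Put $c=1/(8C)$. Since $|R|/2^m\le2^{-b-u}$ and $m|G|2^{2k-n}\le n^{-1/3}$, these tuples contribute at most
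\begin{equation}\label{eq:bu}
n^{-b/3}e^{n/4-un/4}.
\end{equation}
With $T=\lceil4M\rceil+5$, the terms with $u\ge T$ sum to at most $e^{-Mn}/2$.

\smallskip\noindent\underline{Step 3: The case $u<T$.}
We claim that $b>m/4$. Suppose not. Remove from $I$ the set $B_1\cup B_2$ and all extra coordinates. This leaves a set $I'$ with $|I'|\ge m-2b-8T\ge m/3$. Fix $y$ outside $I'$, and fix one of the $3^l$ values of $g(y)$. Then $f(y)$ is determined, and membership in $R$ prescribes the value of $\sum_{a\in I'}y_a\theta_a$. Each $\theta_a$ is $L$-free. Lemma \ref{lem:four}(b) gives
\[
2^{-T}<3^{4T}\big(L^{-1}+(m/6)^{-1/2}\big),
\]
which is false for large $L$ and $n$. So $b>m/4$, and the remaining terms \eqref{eq:bu} sum to $n^{-\Omega(n)}$.
\end{proof}

\begin{proposition}\label{prop:half}
In the setting of Section \ref{sec:spread}, let $p=\frac12$, $|N|\ge n-2k$ and $1\le k'\le k$, and fix $d>0$. Then
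\[
\Prob\{\text{\rm(S2), (S3)}\}=O\big((n^{3/2}2^{-n})^{k'}\big).
\]
\end{proposition}

\begin{proof}
Put $\rho=n^{3/2}2^{-n}$, and let $R_i$ again be a fresh copy of row $i$.

Suppose first that $\Prob\{R_i\in V\}<\rho$ for all $i$. Choose $k'$ coordinates in turn so that $\ker A^\top$ projects onto them. By (S3), there are at least $dn$ choices at each step. So at least $(dn)^{k'}$ ordered $k'$-tuples of rows lie in the span of the other rows. The expected number of such tuples in this case is at most $(n\rho)^{k'}$. By Markov's inequality, this case has probability at most $(\rho/d)^{k'}$.

Now suppose that $\Prob\{R_i\in V\}\ge\rho$ for some $i$. Take $L$ from Lemma \ref{lem:freq} with $M=k+4$. Let $w$ be an integer kernel vector given by (S2). For a power $Q$ of $3$ and a Bernoulli vector $X$ on $N$, put
\[
f_Q(x)=Q\,\Prob\{\langle X,w_N\rangle\equiv x\bmod Q\}.
\]
Then $\max f_L\le2$ by Lemma \ref{lem:four}(a), while $\max f_Q\ge Q\rho$. Let $Q>L$ be the first power with $\max f_Q>3$. Then $\max f_Q\le9$ and $Q\le9/\rho$. With $G=\Z/Q$, some $x\in G$ satisfies
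\begin{equation}\label{eq:peak}
1<f_Q(x)-f_L(x)=\sum_{\theta\in\widehat G:\ L\theta\ne0}\ee(-\theta(x))\,\E\,\ee\big(\theta(\langle X,w_N\rangle)\big).
\end{equation}

Take $w$ uniform in $G^n$ and expand the $m$th moment of the right side, as in Step 3 of Proposition \ref{prop:spread}. This moment is at most the sum in Lemma \ref{lem:freq}. So for each $Q$ and $x$, at most $Q^ne^{-Mn}$ vectors $w\in G^n$ satisfy \eqref{eq:peak}. A vector with $\max f_Q\le9$ is annihilated modulo $Q$ by all rows with probability at most $(9/Q)^n$. Summing over $Q$ and $x$ gives at most $n2^n9^ne^{-Mn}\le2^{-kn}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:half}]
Let $\mathcal D$ be the event that the columns, or the rows, take at most $n-k$ distinct nonzero values. It implies $\corank A\ge k$.

For columns, this event corresponds to a partition of the columns and the zero vector into $n+1-k$ classes of equal vectors. There are $(1+o(1))(n^2/2)^k/k!$ such partitions. Each has probability $2^{-kn}$, and given one of them, there is no further coincidence with probability $1-o(1)$. The events for rows and for columns hold together with probability $O(n^{4k}2^{-2kn})$. So $\Prob(\mathcal D)$ has the asymptotics stated in the theorem. It remains to show that $\{\corank A\ge k\}\setminus\mathcal D$ has probability $o(n^{2k}2^{-kn})$.

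Apply ($*$) with $\eta=1/(10k)$ and with $\delta_1$ small in terms of $k$. Call the cyclic set $S$ \emph{plain} if its distinct nonzero columns are independent modulo $3$. A plain cyclic set of nullity $j$ has at most $2j$ columns, and the expected number of such sets is $O(n^{2j}2^{-jn})$. If $j=k$, then $\mathcal D$ holds. By Proposition \ref{prop:half}, plain sets with $j<k$ contribute $O(n^{2k-1/2}2^{-kn})$.

Suppose $S$ is not plain and $\rk S=i$. Its row space is the graph of $j$ linear forms on $\F_3^i$, and one of them is neither zero nor a coordinate. Such a form takes the value $2$ on at least a quarter of $\{0,1\}^i$. Choosing $i$ spanning rows, we bound the expected number of non-plain sets of nullity $j$ by
\[
\sum_{i\le\delta_1n}\binom n{i+j}\binom ni\Big(\frac34\,2^{-j}\Big)^{n-i}\le2^{-jn}e^{-n/5}.
\]
Since $\Lambda^{k-j}\le n^{2k}2^{-(k-j)n}e^{n/20}$, Proposition \ref{prop:spread} shows that these sets contribute $o(2^{-kn})$.
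\end{proof}

\appendix
\section{Probability estimates}

\subsection{Proofs of the standard estimates}

\begin{proof}[Proof of Lemma \ref{lem:odl}]
Some $\dim U$ coordinates determine the others on $U$. Each determined coordinate contributes at most $\max\{q,zp\}=q$. Hence $\E[z^{|X|}\one_{X\in U}]\le q^m(1+zp/q)^d$. The first bound is the case $z=1$, and the last follows from Markov's inequality.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:light}]
The sum is at most $\gamma^{-\gamma pm_0}(1+\gamma p/q)^m$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:form}]
Condition on all but $s'=\min\{s,\lfloor1/(2p)\rfloor\}$ of the coordinates with nonzero coefficients. The events that none of these equals $1$, and that exactly one does, give different values of the form. Each has probability at least $ps'/2\ge\frac18\min\{1,ps\}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:four}]
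For $0\le\alpha\le1$ we have $|1-\alpha+\alpha\ee(t)|^2=1-4\alpha(1-\alpha)\sin^2\pi t$. Hence
\begin{equation}\label{eq:char}
|1-\alpha+\alpha\ee(t)|\le\exp\big(-4\min\{\alpha,1-\alpha\}\|t\|^2\big).
\end{equation}

(a) A nonzero frequency in $(\Z/L)^h$ is a power of $3$ times a vector that is nonzero modulo $3$. So the corresponding combination of the $w_a$ is nonzero modulo $L$ in at least $L^2h\log L/(4p)$ coordinates. By \eqref{eq:char}, its Fourier coefficient is at most $L^{-h}$. Now apply Fourier inversion.

(b) By Fourier inversion, \eqref{eq:char} and H\"older's inequality, it suffices to bound $\E\exp(-4ps\sum_a\|\theta_a(v)\|^2)$ for one $L$-free tuple and uniform $v\in G$. By duality, the image of $v\mapsto(\theta_a(v))_a$ contains $(L^{-1}\Z/\Z)^h$. So the expectation is at most
\[
\Big(\max_y\frac1L\sum_{b=1}^Le^{-4ps\|y+b/L\|^2}\Big)^h\le\Big(\frac1L+\int_{\mathbb R}e^{-4pst^2}dt\Big)^h.\qedhere
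\]
\end{proof}

\subsection{Necessity of the condition in Theorem \ref{thm:main}}

\begin{proposition}\label{prop:nec}
Let $1\le k\le n-2$, and suppose that $\kappa$ is bounded below by a positive constant. Then $P_k\ge c\kappa E_k$ for an absolute constant $c>0$. In particular, \eqref{eq:main} fails.
\end{proposition}

\begin{proof}
We have $\kappa\le k(pn)^2e^{-p(n-k)}$, which is at most $2/\log n$ when $k\le n/\log^3n$. So $k>n/\log^3n$. Put $r=n-k\ge2$.

For a row index $i$ and a set $S$ of $k+1$ columns, consider the following conditions.
\begin{enumerate}
\item The columns in $S$ are supported on row $i$, and at least two of them are nonzero.
\item The other $r-1$ columns are nonzero, none is the $i$th coordinate vector, and no two are the same coordinate vector.
\item Fewer than $k$ rows other than row $i$ vanish on these $r-1$ columns.
\end{enumerate}
Together they imply that $\corank A\ge k$ and that $\Omega_0(k)$ fails. The resulting events are disjoint for different pairs $(i,S)$.

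Condition (1) is independent of the other two. It has probability at least $c'\min\{1,pk\}^2q^{(n-1)(k+1)}$. Condition (2) has probability at least
\[
\tfrac14-npq^{n-1}-n^3(pq^{n-1})^2=\tfrac14-o(1).
\]

Condition (3) has probability $1-o(1)$. Indeed, if $r\ge n/100$, the expected number of vanishing rows is at most $2n^{0.99}=o(k)$. If $r<n/100$, the number of nonvanishing rows is binomial with mean at least $\frac12(n-1)\min\{1,p(r-1)\}$. This mean exceeds $2r$ and tends to infinity, so the number is at least $r$ with probability $1-o(1)$.

Summing over the $n\binom n{k+1}$ pairs $(i,S)$ gives $P_k\ge c\kappa E_k$. The last assertion follows from \eqref{eq:E}.
\end{proof}

\end{document}
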